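# Optimal approximation of independent sets in bounded-degree graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time $O(d/\log^2 d)$-approximation algorithm for maximum weight independent set in graphs of maximum degree $d$. This matches the known hardness of approximation up to a constant factor. The algorithm rounds the Lovász theta relaxation, whose integrality gap we show to be $\Theta(d/\log^2 d)$. The proof interpolates between a model in which edges are only penalized and one in which they are effectively forbidden. A random field built from the semidefinite solution pays for the increase in the penalty.

## 1. Introduction

How well can a maximum independent set be approximated in graphs of maximum degree $d$? The minimum-degree greedy algorithm has ratio $(d+2)/3$ [11]. Krysta, Mari and Zhi [14] showed that no tie-breaking rule brings it below $(d+1)/3-O(1/d)$. For unrestricted algorithms, the best previous results were as follows. All logarithms are natural, and $\tilde O$ hides powers of $\log\log d$.

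* **Polynomial time.** The best ratio was $O(d\log\log d/\log d)$, due to Alon and Kahale [1], Halldórsson [10] and Halperin [12], building on Karger, Motwani and Sudan [13].
* **Time exponential in $d$.** Bansal, Gupta and Guruganesh [4], building on Bansal [3], obtained ratio $\tilde O(d/\log^2 d)$ in time $2^{O(d)}\mathrm{poly}(n)$, using $d$ levels of a semidefinite hierarchy.
* **The theta function.** The same paper [4] bounded its integrality gap by $\tilde O(d/\log^{3/2}d)$. That proof is nonconstructive, and finding a rounding algorithm was left open.
* **Hardness.** Austrin, Khot and Safra [2] proved hardness $\Omega(d/\log^2 d)$ under the Unique Games Conjecture. Bhangale and Khot [5] removed the conjecture: for some $c>0$ and every large constant $d$, no randomized polynomial-time algorithm has ratio $cd/\log^2d$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

We close these gaps. For a graph $G=(V,E)$ with weights $c_v\ge0$, the theta function $\vartheta(G,c)$ is the maximum of $\sum_v c_vy_v$ over vectors $a_0,(a_v)_{v\in V}$ satisfying

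$$\|a_0\|=1,\qquad \langle a_0,a_v\rangle=\|a_v\|^2=y_v,\qquad \langle a_u,a_v\rangle=0\quad(uv\in E).\tag{1}$$

It is at least the maximum weight of an independent set. For unit weights we write $\vartheta(G)$, and $\alpha(G)$ denotes the independence number.

**Theorem 1.** *There are an absolute constant $C$ and a randomized algorithm that, given a graph of maximum degree $d\ge2$ with nonnegative weights $c$, outputs an independent set $I$ with*
$$\mathbb E\,c(I)\ \ge\ \frac{\log^2 d}{Cd}\,\vartheta(G,c).$$
*Its running time is bounded by a fixed polynomial in the input size, independent of $d$.*

Together with [5], this shows that **the optimal approximation ratio for constant degree $d$ is $\Theta(d/\log^2d)$**, unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

The main step is a new rounding theorem. For $0<\rho\le1$, a *$\rho$-embedding* of $G$ is a family of unit vectors $x_v$ with $\langle x_u,x_v\rangle\le-\rho$ on every edge. This is a vector $k$-coloring with $k=1+1/\rho$. For $z>0$ put
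$$b(z)=-\log(1-e^{-z}).$$
The function $b$ is decreasing and is its own inverse. It satisfies $e^{-z}\le b(z)\le\log(1+1/z)$ and $\int_0^\infty b=\pi^2/6$.

**Theorem 2.** *There is an absolute constant $d_0$ with the following property. Let $d\ge d_0$, and let $G$ have $n$ vertices and average degree at most $d$. Given a $\rho$-embedding of $G$, a randomized algorithm running in time $\mathrm{poly}(n,d)$ outputs an independent set $I$ with*
$$\mathbb E|I|\ \ge\ \frac{n\log d}{20\,d\;b(\rho\log d/8)}.$$

In particular, vector $O(\log d)$-colorable graphs have independent sets of size $\Omega(n\log d/d)$. In this range of $k$, the bound $\Omega(n/(d^{1-2/k}\sqrt{\log d}))$ of [13] does not beat greedy. Neither does the recent bound $\Omega(n\log d/(rd))$ for $K_r$-free graphs, when $r$ is of order $\log d$. That bound is due to OpenAI [17] for fixed $r$, with the dependence on $r$ due to Kang; see [6].

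**Theorem 3.** *The supremum of $\vartheta(G)/\alpha(G)$ is $\Theta(d/\log^2d)$ over graphs of maximum degree at most $d$, and $\Theta(d/\log^{3/2}d)$ over graphs of average degree at most $d$. Both upper bounds are achieved by randomized polynomial-time rounding.*

These results concern the dependence on $d$. We do not determine the leading constant or improve the ratios for small degrees, and the polynomial in the running time has large degree.

**Method.** We allow sets that contain edges, at a cost of $\beta$ per edge. For small $\beta$, a product measure shows that the free energy is large. For large $\beta$, large free energy forces a large independent set. Raising $\beta$ lowers the free energy at a rate equal to the expected number of edges in the set. We show that a random field with covariance $\langle x_u,x_v\rangle$ raises it at essentially $\rho(e^\beta-1)$ times that rate. We can therefore follow the equation $\dot\beta=\rho(e^\beta-1)$ with almost no loss, and its solutions blow up in finite time.

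Several tools are borrowed. Random projections of the vectors come from [13], and the use of level sets of (1) from [1, 12]. Gaussian interpolation is classical, and was used for free energies in [9]. Equation (3) below is an approximate form of the Georgii–Nguyen–Zessin identity for Gibbs point processes. The idea that Glauber dynamics quickly becomes *locally* stationary, even when it mixes slowly, is due to Liu, Mohanty, Raghavendra, Rajaraman and Wu [15].

## 2. The soft-core model

Fix $G$ and a $\rho$-embedding in $\mathbb R^n$, and write $X_{uv}=\langle x_u,x_v\rangle$. For $S\subseteq V$, let $e(S)$ be the number of edges inside $S$. For $\theta\in\mathbb R^V$, $\beta\ge0$ and a probability distribution $\nu$ on subsets of $V$, define
$$U(S)=\sum_{v\in S}\theta_v-\beta e(S),\qquad F_{\theta,\beta}(\nu)=H(\nu)+\mathbb E_\nu U(S),$$
where $H$ is Shannon entropy. Let $Z=\sum_Se^{U(S)}$ and $\pi(S)=e^{U(S)}/Z$. Then $F_{\theta,\beta}$ is concave, and
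$$F_{\theta,\beta}(\nu)=\log Z-D(\nu\|\pi)\le\log Z,\tag{2}$$
where $D$ is relative entropy.

Define the *insertion weights* and the *imbalance* of $\nu$ by
$$w_v(S)=\mathbf 1_{v\notin S}\,e^{\theta_v-\beta|N(v)\cap S|},$$
$$\eta_v(\nu)=\sum_{S\not\ni v}\big|\nu(S+v)-w_v(S)\nu(S)\big|,\qquad \eta(\nu)=\sum_v\eta_v(\nu).$$
The function $\eta$ is convex, and $\eta(\pi)=0$. Directly from the definition, every function $\varphi$ satisfies
$$\big|\mathbb E_\nu[w_v(S)\varphi(S)]-\mathbb E_\nu[\mathbf 1_{v\in S}\,\varphi(S-v)]\big|\le\eta_v(\nu)\|\varphi\|_\infty.\tag{3}$$

Let $\sigma$ be uniform in $\{-1,1\}^n$, and put $\xi_v=\langle\sigma,x_v\rangle$. Then
$$\mathbb E\xi_v=0,\qquad \mathbb E\xi_u\xi_v=X_{uv},\qquad|\xi_v|\le\sqrt n,\qquad \mathbb Ee^{\lambda\xi_v}\le e^{\lambda^2/2}\quad(\lambda\in\mathbb R).$$
Define two functions of $S$, both linear in $\xi$:
$$f(S)=\sum_{v\in S}\xi_v,\qquad g(S)=\sum_vw_v(S)\xi_v.$$
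The following lemma is the only place where we use that $X_{uv}\le-\rho$ on edges.

**Lemma 4 (edges force fluctuations).** *Suppose $e^\beta\le K$ and $e^{\theta_v}\le K$ for all $v$. Then every distribution $\nu$ satisfies*
$$\mathbb E_\xi\mathbb E_\nu(f^2-g^2)\ \ge\ 2\rho(e^\beta-1)\,\mathbb E_\nu e(S)-\sum_ve^{2\theta_v}-2nK\eta(\nu).$$

*Proof.* Let $A$ be the adjacency matrix and let $p_{uv}=\Pr_\nu[u,v\in S]$. The left side equals
$$\sum_{u,v}X_{uv}\big(p_{uv}-\mathbb E_\nu[w_uw_v]\big).$$
The diagonal terms sum to at least $-\sum_ve^{2\theta_v}$.

If $u\neq v$ and $v\in S$, then $w_u(S-v)=e^{\beta A_{uv}}w_u(S)$. Apply (3) first at $v$ with $\varphi=w_u$, and then at $u$ with $\varphi(S)=e^{\beta A_{uv}}\mathbf 1_{v\in S}$. This gives
$$\big|\mathbb E_\nu[w_uw_v]-e^{\beta A_{uv}}p_{uv}\big|\le K(\eta_u+\eta_v).$$
So, up to an error of at most $2nK\eta$, the off-diagonal terms sum to
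$$-2(e^\beta-1)\sum_{uv\in E}X_{uv}p_{uv}\ \ge\ 2\rho(e^\beta-1)\,\mathbb E_\nu e(S).\qquad\square$$

### Parameters

In Sections 2–4, $G$ has at most $dn/2$ edges and $d$ exceeds a sufficiently large absolute constant. Set
$$L=\log d,\qquad s=\frac L8,\qquad \beta_0=b(\rho s),\qquad p=\frac{L}{4d\beta_0},\qquad\theta^0_v=-\frac{5L}8\quad(v\in V).$$
Theorem 2 asks for expected size $np/5$. If $\beta_0\ge L/2$, then $np\le n/(2d)$, and the greedy algorithm suffices, since it finds at least $n/(d+1)$ vertices [11]. So assume $\beta_0<L/2$. Since also $\beta_0\ge e^{-\rho s}\ge d^{-1/8}$, we have
$$\frac1{2d}<p\le Ld^{-7/8}<1.\tag{4}$$
Our schedule for the penalty is $\beta(t)=b(\rho(s-t))$, for $0\le t<s$. It increases from $\beta_0$ to infinity and satisfies
$$\dot\beta=\rho(e^\beta-1).\tag{5}$$
Let $\nu_0$ be the distribution that includes each vertex independently with probability $p$.

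**Lemma 5 (the two endpoints).**

*(a) $F_{\theta^0,\beta_0}(\nu_0)\ge npL/10+3n/d$.*

*(b) If $\beta\ge L/2$, then for all $\theta$ and $\nu$,*
$$F_{\theta,\beta}(\nu)\le\frac L2\,\mathbb E_\nu\big(|S|-e(S)\big)+d^{-1/2}\sum_ve^{\theta_v}.$$

*Proof.* (a) We have $H(\nu_0)\ge np\log(1/p)$ and $\beta_0\mathbb E_{\nu_0}e(S)\le\beta_0p^2dn/2=npL/8$. By (4),
$$F_{\theta^0,\beta_0}(\nu_0)\ge np\Big(\frac{7L}8-\log L-\frac{5L}8-\frac L8\Big)\ge np\Big(\frac L{10}+6\Big),$$
and $6np\ge3n/d$.

(b) Apply (2) with field $\theta_v-L/2$ and penalty $0$:
$$H(\nu)+\mathbb E_\nu\sum_{v\in S}(\theta_v-L/2)\le\sum_v\log(1+e^{\theta_v-L/2})\le d^{-1/2}\sum_ve^{\theta_v}.$$
Now use $\beta\ge L/2$. $\square$

Deleting one endpoint of each edge inside $S$ leaves an independent set of size at least $|S|-e(S)$.

The random fields below will satisfy $\mathbb Ee^{\lambda(\theta_v-\theta_v^0)}\le e^{\lambda^2t/2}$ at time $t\le s$. For such fields,
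$$\mathbb Ee^{\theta_v}\le d^{-1/2},\qquad \mathbb Ee^{2\theta_v}\le d^{-5/4}e^{2t},\qquad\text{and}\qquad \frac n2\int_0^sd^{-5/4}e^{2t}\,dt\le\frac n{4d}.\tag{6}$$

## 3. The interpolation

We first prove that an independent set of size $np/5$ exists. This already gives the integrality gap bounds. Section 4 makes the argument algorithmic.

Let $\zeta$ be a centered Gaussian vector with covariance $X$, and put
$$\theta(t)=\theta^0+\sqrt t\,\zeta,\qquad\Phi(t)=\mathbb E_\zeta\log Z\big(\theta(t),\beta(t)\big).$$
The Hessian of $\log Z$ in $\theta$ is the covariance matrix of the indicators $\mathbf 1_{v\in S}$ under $\pi$. Also $\partial_\beta\log Z=-\mathbb E_\pi e(S)$. Gaussian integration by parts therefore gives
$$\Phi'(t)=\mathbb E_\zeta\Big[\tfrac12\,\mathbb E_\xi\operatorname{Var}_\pi f-\dot\beta\,\mathbb E_\pi e(S)\Big],$$
where $\xi$ is independent of $\zeta$.

Since $\eta(\pi)=0$, equation (3) gives $\mathbb E_\pi f=\mathbb E_\pi g$. Hence
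$$\operatorname{Var}_\pi f=\mathbb E_\pi f^2-(\mathbb E_\pi g)^2\ge\mathbb E_\pi(f^2-g^2).$$
Apply Lemma 4. By (5), the terms containing $e(S)$ cancel, leaving
$$\Phi'(t)\ge-\tfrac12\sum_v\mathbb Ee^{2\theta_v(t)}.$$
Let $t^*<s$ satisfy $\beta(t^*)=L/2$. By (2), Lemma 5 and (6),
$$\frac L2\,\alpha(G)+\frac nd\ \ge\ \Phi(t^*)\ \ge\ \Phi(0)-\frac n{4d}\ \ge\ \frac{npL}{10}+\frac nd.$$
Thus $\alpha(G)\ge np/5$.

## 4. The algorithm

We cannot expect to sample from $\pi$ efficiently. Instead, we track the free energy of the actual distribution of the algorithm's state, and we need only that its imbalance is small. Put
$$K=(nd)^2,\qquad\delta=K^{-7},\qquad T=\lceil4K^4\delta^{-6}\rceil,\qquad\beta_j=\beta(j\delta^2).$$

If $\beta(t)<L/2$, then $\rho(s-t)>b(L/2)\ge d^{-1/2}$, and so $\rho(s-t-\delta^2)>2/d\ge b(L)$. Hence $t+\delta^2<s$ and $\beta(t+\delta^2)\le L$. There is therefore a first index $J$ with $\beta_J\ge L/2$, and it satisfies $J\delta^2<s$ and $\beta_J\le L$.

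While $\beta\le L$ we have $\ddot\beta=\rho^2e^\beta(e^\beta-1)\le d^2$. Consequently
$$\beta_{j+1}-\beta_j\le\delta^2\rho(e^{\beta_j}-1)+\delta^4d^2\qquad(j<J).\tag{7}$$

**Algorithm.** Sample $S$ from $\nu_0$. For $j=0,\dots,J-1$, do the following, with insertion weights computed from $(\theta^j,\beta_j)$.

1. **Check.** If $\|\theta^j\|_\infty>\log K$, stop and output $\emptyset$.
2. **Relax.** Choose $r$ uniformly from $\{0,\dots,T-1\}$ and perform $r$ Glauber steps. A step picks a uniform vertex $v$ and computes $w=w_v(S\setminus\{v\})$. It replaces $S$ by $S\cup\{v\}$ with probability $w/(1+w)$, and by $S\setminus\{v\}$ otherwise.
3. **Push.** Draw a fresh copy of $\xi$. Make at most one change to $S$: each $v\notin S$ is added with probability $\delta\xi_v^+w_v(S)$, and each $v\in S$ is removed with probability $\delta\xi_v^-$. These events are mutually exclusive, and $\xi_v^\pm=\max(\pm\xi_v,0)$.
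4. **Update.** Set $\theta^{j+1}=\theta^j+\delta\xi$.

Finally, delete one endpoint of each edge inside $S$ and output the resulting set $I$.

The probabilities in step 3 sum to at most $\delta n^{3/2}K<1$, so the step is well defined. The total number of steps is polynomial in $n$ and $d$.

Call $(\theta,\beta)$ *admissible* if $\|\theta\|_\infty\le\log K$ and $0\le\beta\le L$. We will use the crude bounds
$$|U(S)|\le K/2,\qquad|F_{\theta,\beta}(\nu)|\le K,\tag{8}$$
which hold whenever $\|\theta\|_\infty\le1+\log K$ and $0\le\beta\le L$.

**Lemma 6 (relaxing).** *For admissible parameters, step 2 turns any distribution $\nu$ into a distribution $\bar\nu$ with $F(\bar\nu)\ge F(\nu)$ and $\eta(\bar\nu)\le\delta^3$.*

*Proof.* Let $P_v$ be the Glauber update at $v$, and let $P=\frac1n\sum_vP_v$. For any distribution $\mu$,
$$\|\mu-\mu P_v\|_1=2\sum_{S\not\ni v}\frac{|\mu(S+v)-w_v(S)\mu(S)|}{1+w_v(S)}\ge\frac{\eta_v(\mu)}K.$$
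The distribution $\mu P_v$ has the same marginal outside $v$ as $\mu$, and the same conditional law at $v$ as $\pi$. By (2), the chain rule and Pinsker's inequality,
$$F(\mu P_v)-F(\mu)=D(\mu\|\mu P_v)\ge\frac{\eta_v(\mu)^2}{2K^2}.$$
Concavity of $F$ and Cauchy–Schwarz give
$$F(\mu P)-F(\mu)\ge\frac{\eta(\mu)^2}{2n^2K^2}\ge\frac{\eta(\mu)^2}{2K^3}.$$
So $F(\nu P^r)$ is nondecreasing in $r$, and (8) gives $\sum_{r<T}\eta(\nu P^r)^2\le4K^4$.

Now $\bar\nu=\frac1T\sum_{r<T}\nu P^r$. Concavity gives $F(\bar\nu)\ge F(\nu)$. Convexity of $\eta$ and Cauchy–Schwarz give $\eta(\bar\nu)\le(4K^4/T)^{1/2}\le\delta^3$. $\square$

**Lemma 7 (pushing).** *Let $j<J$, let $(\theta,\beta_j)$ be admissible, and suppose $\eta(\nu)\le\delta^3$. Let $\nu_\xi$ be the distribution that step 3 produces from $\nu$ for a given $\xi$. Then*
$$\mathbb E_\xi F_{\theta+\delta\xi,\,\beta_{j+1}}(\nu_\xi)\ \ge\ F_{\theta,\beta_j}(\nu)-\frac{\delta^2}2\sum_ve^{2\theta_v}-2\delta^3K^6.$$

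*Proof.* Counting the probability flowing into and out of $S$ gives
$$\begin{aligned}\frac{\nu_\xi(S)-\nu(S)}\delta={}&\sum_{v\in S}\big[\xi_v^+w_v(S-v)\nu(S-v)-\xi_v^-\nu(S)\big]\\&+\sum_{v\notin S}\big[\xi_v^-\nu(S+v)-\xi_v^+w_v(S)\nu(S)\big].\end{aligned}$$
Replace $w_v(S-v)\nu(S-v)$ by $\nu(S)$ in the first sum, and $\nu(S+v)$ by $w_v(S)\nu(S)$ in the second. The right side becomes $\nu(S)\psi(S)$, where $\psi=f-g$. Thus the vector $q(S)=\nu(S)(1+\delta\psi(S))$ satisfies
$$\|\nu_\xi-q\|_1\le\delta\sum_v|\xi_v|\eta_v(\nu)\le\delta^3.\tag{9}$$
Also $|\psi|\le n^{3/2}K\le K^2$, so $|\delta\psi|\le1/2$ and $0\le q(S)\le2$.

Let $h(x)=-x\log x$. Let $U'=U+\delta f-(\beta_{j+1}-\beta_j)e(\cdot)$ be the function $U$ for the new parameters. The formula
$$F'(q)=\sum_S\big[h(q(S))+q(S)U'(S)\big]$$
extends the new free energy to all nonnegative vectors. We estimate $F'(q)$ and then compare it with $F'(\nu_\xi)$.

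For $x\geq 0$ and $|z|\le1/2$,
$$h(x(1+z))=(1+z)h(x)-x(1+z)\log(1+z)\ge(1+z)h(x)-x\Big(z+\frac{z^2}2+|z|^3\Big).$$
For every $S$ we have $\mathbb E_\xi\psi(S)=\mathbb E_\xi f(S)=0$. Therefore
$$\mathbb E_\xi\sum_Sh(q(S))\ge H(\nu)-\frac{\delta^2}2\,\mathbb E_\xi\mathbb E_\nu\psi^2-\delta^3K^6,$$
$$\mathbb E_\xi\sum_Sq(S)U'(S)=\mathbb E_\nu U-(\beta_{j+1}-\beta_j)\mathbb E_\nu e(S)+\delta^2\,\mathbb E_\xi\mathbb E_\nu[f\psi].$$
Add these and use $f\psi-\psi^2/2=(f^2-g^2)/2$. By Lemma 4 and (7), the terms $\delta^2\rho(e^{\beta_j}-1)\mathbb E_\nu e(S)$ cancel. Since $d^2e(S)\le K$, we obtain
$$\mathbb E_\xi F'(q)\ge F_{\theta,\beta_j}(\nu)-\frac{\delta^2}2\sum_ve^{2\theta_v}-\delta^3K^6-\delta^4K-\delta^5nK.\tag{10}$$

For the comparison, let $\gamma=2^{-n}\delta^3$. On $(0,2]$ we have
$$|h'(x)|\le2+\log(1/\gamma)+\log^+(\gamma/x).$$
Here $2+\log(1/\gamma)\le K/2$, and the last term has integral $\gamma$. Hence $|h(x)-h(y)|\le\frac K2|x-y|+\gamma$ on $[0,2]$. Summing over $S$ and using (8) and (9) gives
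$$|F'(\nu_\xi)-F'(q)|\le(K+1)\delta^3.$$
This error and the last three terms of (10) total at most $2\delta^3K^6$. $\square$

**Proof of Theorem 2.** Draw all $J$ copies of $\xi$ in advance, so that $\theta^j$ is defined for every $j\le J$. Let $\tau$ be the round in which step 1 stops the algorithm, with $\tau=J$ if it never does. This is a stopping time for the sequence of fields.

For $j\le\tau$, let $\nu_j$ be the law of $S$ after $j$ rounds, conditioned only on the first $j$ copies of $\xi$. Put $F_j=F_{\theta^j,\beta_j}(\nu_j)$. The next copy of $\xi$ is independent of everything before it, so Lemmas 6 and 7 apply whenever $j<\tau$. Summing over rounds,
$$\mathbb EF_\tau\ge F_0-\frac{\delta^2}2\sum_{j<J}\sum_v\mathbb Ee^{2\theta_v^j}-2J\delta^3K^6.$$
The field $\theta^j$ satisfies (6) with $t=j\delta^2$. Comparing the sum with the integral in (6), the first subtracted term is at most $n/(4d)$. The second is at most $2s/K\le n/(4d)$. By Lemma 5(a),
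$$\mathbb EF_\tau\ge\frac{npL}{10}+\frac{2n}d.\tag{11}$$

Stopping early requires $|\theta_v^j-\theta_v^0|>\log(nd)$ for some $v$ and $j$. Doob's inequality, applied to the exponential of this random walk, and a union bound over $v$ give
$$\Pr[\tau<J]\le2n\exp\Big(-\frac{\log^2(nd)}{2s}\Big)\le\frac{2n}{(nd)^4}=\frac{2n}{K^2}.$$
By (8), this event contributes at most $2n/K\le n/d$ to $\mathbb EF_\tau$. On the event $\tau=J$, apply Lemma 5(b) and $|I|\ge|S|-e(S)$. Using (6) once more,
$$\mathbb EF_\tau\le\frac L2\,\mathbb E|I|+\frac{2n}d.$$
Comparison with (11) gives $\mathbb E|I|\ge np/5=nL/(20d\beta_0)$. $\square$

*Precision.* We have used real arithmetic for readability. The algorithm makes polynomially many random choices, and their probabilities can be computed with exponentially small error using polynomially many bits. This changes the law of the output negligibly. The thresholds in step 1 and in the definition of $J$ also tolerate such errors, which are absorbed by the slack in Lemma 5(a).

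## 5. Rounding the theta function

We first add weights. Here it matters that Theorem 2 needs only a bound on the average degree.

**Lemma 8.** *Let $G$ have maximum degree at most $d$, where $d\ge d_0$, and let $L=\log d$. Given weights $c\geq 0$ and a $\rho$-embedding, one can find in randomized polynomial time an independent set $I$ with*
$$\mathbb E\,c(I)\ge\frac{c(V)\,L}{160\,d\;b(\rho L/8)}.$$

*Proof.* We may assume $c(V)>0$, and scale so that $c(V)=2n$. Discard the vertices of weight less than $1$. Round each remaining weight down to a power of two, $m_v$. Then $n'=\sum_vm_v$ lies between $c(V)/4$ and $2n$.

Form a graph $G'$ on the $n'$ pairs $(v,i)$ with $i\in\mathbb Z/m_v\mathbb Z$. Join $(u,i)$ to $(v,j)$ when $uv\in E$ and $i\equiv j\pmod{\min(m_u,m_v)}$. An edge $uv$ gives $\max(m_u,m_v)\le m_u+m_v$ edges of $G'$. So $G'$ has at most $dn'$ edges, and its average degree is at most $2d$.

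Assigning $x_v$ to $(v,i)$ gives a $\rho$-embedding of $G'$. Theorem 2, applied with $2d$, finds an independent set $I'$ in $G'$ with
$$\mathbb E|I'|\ge\frac{n'L}{40d\,b(\rho L/8)}.$$
For each integer $r$ with $0\le r<\max_vm_v$, the set $I_r=\{v:(v,r\bmod m_v)\in I'\}$ is independent in $G$. The average over $r$ of $\sum_{v\in I_r}m_v$ is exactly $|I'|$. Output the heaviest $I_r$. $\square$

**Proof of Theorem 1.** If $d<d_0$, the heaviest class of a greedy $(d+1)$-coloring suffices, since $\vartheta(G,c)\le c(V)$. So assume $d\ge d_0$, and let $L=\log d$.

In polynomial time, compute a feasible solution of (1) with value at least $\vartheta(G,c)/2$; see [8]. For $0<y\le1$, let $V_y=\{v:y_v\ge y\}$. When $0<y_v<1$, define the unit vector
$$x_v=\frac{a_v-y_va_0}{\sqrt{y_v(1-y_v)}}.$$
If $y_v=1$, then $a_v=a_0$, so every neighbor $u$ of $v$ has $y_u=0$. Such a vertex is isolated in $G[V_y]$, and we give it an arbitrary unit vector. On each edge of $G[V_y]$,
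$$\langle x_u,x_v\rangle=-\sqrt{\frac{y_uy_v}{(1-y_u)(1-y_v)}}\le-y.$$
Thus $G[V_y]$ has a $y$-embedding.

Apply Lemma 8 to $G[V_y]$ for each of the at most $n$ positive values $y=y_v$, and output the best set found. Let $\mathrm{ALG}$ be its expected weight. Every nonempty $V_y$ equals $V_{y'}$ for one of these values $y'\ge y$. Since $b$ is decreasing, all $y\in(0,1]$ satisfy
$$c(V_y)\le\frac{160d}L\,b(yL/8)\,\mathrm{ALG}.$$
Integrating over $y$,
$$\frac{\vartheta(G,c)}2\le\sum_vc_vy_v=\int_0^1c(V_y)\,dy\le\frac{160d}L\cdot\frac8L\cdot\frac{\pi^2}6\cdot\mathrm{ALG}.\qquad\square$$

The output never weighs more than $\vartheta(G,c)$. Hence the best of $O(nd)$ independent runs attains half the guarantee of Theorem 1 with probability at least $1-e^{-n}$.

## 6. Proof of Theorem 3

We may assume that $d$ is a large integer. Write $L=\log d$.

**Upper bounds.** The bound for maximum degree follows from Theorem 1.

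Suppose now that $G$ has average degree at most $d$. Take the sets $V_y$ as above, with unit weights, and let $n_y=|V_y|$. If $n_y>0$, then $G[V_y]$ has average degree at most $d_y=dn/n_y$, and $d\le d_y\le dn$. Apply Theorem 2 to each of these graphs with parameter $d_y$, and also run greedy on $G$. The expected size $\mathrm{ALG}$ of the best output satisfies
$$\mathrm{ALG}\ge\frac{n_y^2L}{20dn\,b(yL/8)}\qquad\text{and}\qquad\mathrm{ALG}\ge\frac n{2d}.$$
Multiplying these gives $n_y\le d\sqrt{40\,b(yL/8)/L}\cdot\mathrm{ALG}$. Since $\int_0^\infty\sqrt b<\infty$, integration over $y$ yields $\vartheta(G)=O(d/L^{3/2})\cdot\mathrm{ALG}$.

**Lower bound for maximum degree.** This construction follows the random sparsification approach of [2, 7], and is included for completeness.

Let $\rho=1/L$, $\ell=d^4$, $Q=\{-1,1\}^\ell$ and $n=2^\ell$. A *random pair* $(x,x')$ has $x$ uniform in $Q$, and $x_i'=-x_i$ with probability $(1+\rho)/2$, independently for each $i$.

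The reverse hypercontractive inequality [16] states that $\rho$-correlated uniform points of $Q$ lie respectively in two given sets of density $\mu$ with probability at least $\mu^{2/(1-\rho)}$. Apply it to $(x,-x')$ and the sets $B$ and $-B$. Every $B\subseteq Q$ of density $\mu\ge1/d$ then satisfies
$$\Pr[x,x'\in B]\ge\mu^{2/(1-\rho)}\ge e^{-3}\mu^2.$$

Sample $M=\lceil dn/40\rceil$ independent random pairs. Let $k=\lceil2000nL/d\rceil$ and $\mu=k/n$. The probability that some $k$-set contains no sampled pair is at most
$$(e/\mu)^k\exp(-e^{-3}\mu^2M)\le\exp\big(kL-50e^{-3}kL\big)\le e^{-kL}.$$

Call a pair *bad* if $|\langle x,x'\rangle/\ell+\rho|>1/d$. By Chebyshev's inequality, a pair is bad with probability at most $d^{-2}$. Delete all endpoints of bad pairs. By Markov's inequality, there are at most $n/10$ of them with probability at least $1-1/d$. Also delete the at most $2M/d\le n/10$ points that occur in more than $d$ pairs.

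For some outcome, the remaining points and pairs form a simple graph $G_d$ with $n_0\ge n/2$ vertices, maximum degree at most $d$, and
$$\alpha(G_d)<k=O(n_0L/d).$$

Let $X$ be the Gram matrix of the remaining points, scaled to unit length. Let $R_{uv}=-\rho-X_{uv}$ on edges, and $R_{uv}=0$ elsewhere. Each row of $R$ has absolute sum at most $1$, so $\mathrm{Id}+R\succeq0$. Hence $(X+\mathrm{Id}+R)/2$ is the Gram matrix of unit vectors $z_v$ with inner product exactly $-\rho/2$ on every edge.

Take a unit vector $a_0$ orthogonal to all $z_v$. Put $y=\rho/(2+\rho)$ and $a_v=ya_0+\sqrt{y(1-y)}\,z_v$. These vectors satisfy (1), so $\vartheta(G_d)\ge n_0/(2L+1)$. Therefore $\vartheta(G_d)/\alpha(G_d)=\Omega(d/L^2)$.

**Lower bound for average degree.** Take the graph $G_{d'}$ with $d'=\lfloor d\sqrt L\rfloor$, and let $n_0$ be its number of vertices. Add disjoint cliques of size $\lfloor d/2\rfloor$ on a total of $n_1$ new vertices, where $2n_0\sqrt L\le n_1\le3n_0\sqrt L$.

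The degree sum is at most $n_0d\sqrt L+n_1d/2\le n_1d$, so the average degree is at most $d$. The new graph has $\vartheta=\Omega(n_0/L)$ and
$$\alpha=O\Big(\frac{n_0\log d'}{d'}+\frac{n_1}d\Big)=O\Big(\frac{n_0\sqrt L}d\Big).$$
The ratio is $\Omega(d/L^{3/2})$. $\square$
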